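\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\og}{\overline{g}}
\newcommand{\hg}{\hat{g}}
\newcommand{\hn}{\hat{\nabla}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\nn}[1]{(\ref{#1})}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\quad$\square$\medskip}

\begin{document}

\title[Lorentzian Poincar\'e-Einstein metrics]{Every globally hyperbolic
conformal manifold is a Poincar\'e-Einstein infinity}
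\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth globally hyperbolic conformal manifold of
dimension at least three is the conformal infinity of an Einstein metric
on a collar of the whole manifold. There is no assumption of analyticity,
symmetry or smallness, and no restriction on the time interval. A solution
given near a compact causally convex set may be retained. If the Cauchy
surface bounds a compact connected manifold $X$, then the Einstein metric
may be taken on all of $\R\times X$, whatever the topology of $X$. The
proof treats the error in the Fefferman-Graham expansion as matter, and
uses null dusts to carry it away from the boundary.
\end{abstract}

\maketitle

\section{Introduction}

The Poincar\'e metric of Fefferman and Graham \cite{FG85,FG} encodes a
conformal structure, of any signature, in an Einstein metric of one more
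dimension. In general their construction gives a formal series. Much of
the later theory, and the AdS/CFT correspondence in particular, presumes
that there is an actual metric behind the series.

Let $M$ be the $n$-dimensional boundary of a manifold, not necessarily
compact, and let $x$ be a defining function for $M$. A metric $g^+$ on the
interior is {\em Poincar\'e-Einstein} if $\Ric(g^+)=-ng^+$ and $x^2g^+$
extends to the boundary as a $C^2$ metric. The conformal class $[\gamma]$
induced on $M$ is the {\em conformal infinity}. The basic problem is to
decide which $(M,[\gamma])$ arise. In Riemannian signature Graham and Lee
\cite{GrL} filled in the conformal structures near the round sphere, and
for positive conformal classes on $S^3$ see \cite{An,Lo,MWYZ}. Compact
fillings can also be obstructed \cite{GH,WY}.

One may first ask for a metric on a collar of $M$. Gover and Leitner
\cite{GL} consider this problem in arbitrary signature, and solve it
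explicitly for certain products of Einstein metrics. For analytic $\gamma$
the formal series converges \cite{FG85,Ki}, and see \cite{LB} for $n=3$.
For smooth Riemannian metrics on closed manifolds, collars were obtained by
Gursky and Sz\'ekelyhidi \cite{GS}.

When $\gamma$ is Lorentzian, $g^+$ is a vacuum spacetime with timelike
infinity. Here there are stationary solutions near anti-de Sitter space
\cite{CD}, and there are the initial boundary value theorems of Friedrich
\cite{Fr}, for $n=3$, and of Enciso and Kamran \cite{EK}, for general $n$.
These theorems give a solution for a short time. They also need initial
data which satisfy the constraint equations and are tied to $\gamma$ by
corner conditions, infinitely many in the smooth case \cite{CV,HW}. Nor can
one simply evolve away from the boundary, since that Cauchy problem is
expected to be ill-posed \cite{Sh}. So these results do not say whether a
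given smooth Lorentzian manifold is a conformal infinity.

Our main result is that it is, provided only that it is globally
hyperbolic. Precisely, let $(M,\gamma)$ be smooth and globally hyperbolic,
with $n\geq3$. The Cauchy surfaces need not be compact. Then on a
neighbourhood of $M\times\{0\}$ in $M\times[0,\infty)$ there is a
Poincar\'e-Einstein metric
$$
g^+=x^{-2}(dx^2+\gamma_x),\qquad \gamma_0=\gamma .
$$
It is smooth for $x>0$, and has a full Fefferman-Graham expansion. Moreover
it can be chosen to extend any such metric given near a compact causally
convex subset of $M$. This is Theorem \ref{collar}. The coefficient of the
expansion which is formally undetermined can be taken as close as we
please, on a compact set, to any formally allowed value. See Corollary
\ref{dense}.

We then pass from collars to fillings. Suppose that a Cauchy surface of $M$
is the boundary of a compact connected manifold $X$. Theorem \ref{fill}
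states that there is a Poincar\'e-Einstein metric on $\R\times X$ with
conformal infinity $[\gamma]$. For example, every globally hyperbolic
conformal structure with Cauchy surface $S^{n-1}$ is filled by
$\R\times B^n$. We should be clear that the collar may become thin as time
goes on, and that the fillings are not claimed to be complete or globally
hyperbolic. The theorems say nothing about the long time evolution of given
initial data.

The idea is as follows. A formal solution is an exact solution of the
Einstein equations with a source, and the source vanishes to infinite order
along $M$. We cannot just delete it in $\{x<\epsilon\}$, since a source
must be conserved. Instead we convert that part of it into null dusts, with
densities of either sign, all of which move away from $M$. The conservation
law for null dust is conformally invariant, so it has no singular
coefficients. Thus the coupled system has estimates, over any fixed time,
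which do not depend on $\epsilon$, while the change we have made is
$O(\epsilon^\infty)$. The dust never returns, and it leaves a vacuum near
the boundary. For the collar we need neither to solve the constraint
equations nor to impose a condition on an inner boundary.

Correcting the formal solution on a thin collar is also the strategy of
\cite{GS}, where the analysis is elliptic. Our gauge is a variant of those
in \cite{GrL,EK}, and adjusting lower order gauge terms to improve indicial
roots is familiar from \cite{HV}. The linear estimates follow the treatment
of the Klein-Gordon equation in \cite{Ho,Va}. We prove them in the form we
need.

Section \ref{formal} concerns formal solutions. In section \ref{system} we
set up the Einstein-dust system, and in section \ref{energy} we solve it.
The collar is constructed in section \ref{collars}, and the fillings in
section \ref{fillings}.

\section{Formal Poincar\'e metrics}\label{formal}

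Throughout, $n\geq3$ and $(M^n,\gamma)$ is smooth and globally hyperbolic.
By \cite{BS} we may write
\begin{equation}\label{split}
M=\R\times\Sigma,\qquad \gamma=-N^2dt^2+\sigma_t ,
\end{equation}
where the level sets of $t$ are Cauchy surfaces. Conversely, any metric
\nn{split} with $\Sigma$ closed is globally hyperbolic. For compact
$C\subset M$, the causal future and past $J^\pm(C)$ are closed and their
intersection is compact. We call $C$ {\em causally convex} if this
intersection is $C$.

On $M\times[0,\infty)$ put $\eta=dx^2+\gamma$, and let $D$ be its
Levi-Civita connection. Indices $a,b$ are tangent to $M$, and Greek indices
include $x$. We write $\theta=x\partial_x$, and $Z^ju$ for the collection
of $j$-th derivatives of a tensor $u$ formed from $\theta$ and the
covariant derivative $\nabla$ along $M$. Let $u$ be smooth for small $x>0$.
We write $u\in\cA^s$ if every $Z^ju$ is $O(x^s)$, locally uniformly on $M$,
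and we put $\cA^\infty=\bigcap_s\cA^s$.

For a metric $\og$ with $\og-\eta\in\cA^2$, set
$E(\og)=\Ric(x^{-2}\og)+nx^{-2}\og$. Thus
\begin{equation}\label{E}
E(\og)=\Ric(\og)+\frac{n-1}{x}\overline\nabla{}^2x+
\Big(\frac{\overline\square x}{x}-n\,\frac{|dx|^2_{\og}-1}{x^2}\Big)\og .
\end{equation}
We say that $\og$ is {\em formal} if $E(\og)\in\cA^\infty$, and
{\em exact at} $p\in M$ if $E(\og)=0$ near $(p,0)$. It is {\em normal} if
it has the form $dx^2+\gamma_x$. A {\em Poincar\'e germ} along a closed set
$C\subset M$ is the germ, along $C\times\{0\}$, of a normal metric which is
exact at the points of $C$.

\begin{lemma}\label{ode}
Suppose that $r_-<r_+$, that $r_-<s\leq s'$, and that $s'\neq r_+$. Let
$u\in\cA^s$ and $(\theta-r_-)(\theta-r_+)u\in\cA^{s'}$. If $s'<r_+$ or
$s>r_+$ then $u\in\cA^{s'}$. Otherwise $u-x^{r_+}u_0\in\cA^{s'}$ for a
smooth tensor $u_0$ on $M$.
\end{lemma}
\pf Put $q=(\theta-r_+)u$. Since $x^{-r_-}q\to0$, integrating
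$\theta(x^{-r_-}q)$ from $0$ gives $q\in\cA^{s'}$. Now integrate
$\theta(x^{-r_+}u)=x^{-r_+}q$ from a fixed positive value of $x$. \epf

\begin{lemma}\label{normal}
If $\og-\eta\in\cA^2$ then, near $M$, a diffeomorphism of the form
${\rm id}+\cA^3$ pulls $x^{-2}\og$ back to $x^{-2}(dx^2+\gamma_x)$ with
$\gamma_x-\gamma\in\cA^2$. It is the identity near each boundary point
where $\og$ is already normal.
\end{lemma}
\pf As in \cite{GrL}, we seek a defining function $xe^\omega$ with
$|dx+x\,d\omega|^2_{\og}=1$ and $\omega|_M=0$. That is,
$$
2\og^{x\beta}\partial_\beta\omega+x|d\omega|^2_{\og}=(1-\og^{xx})/x .
$$
This can be solved in the form $\partial_x\omega=H(x,y,\partial_y\omega)$,
where $H(x,y,p)$ and its $p$-derivatives are in $\cA^1$. The characteristic
equations are ordinary differential equations in $x$ with right-hand sides
in $\cA^1$. So they give a solution $\omega\in\cA^2$. The gradient of
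$xe^\omega$ for $e^{2\omega}\og$ is $\partial_x+\cA^2$, and its flow from
$M$ is the required map. Where $\og$ is normal we obtain $\omega=0$. \epf

We use the following result of Fefferman and Graham
\cite[Chapters 3 and 4]{FG}, together with Borel's lemma. There is a
natural 1-form $\mathcal{D}(\gamma)$, which is zero for odd $n$, with this
property. Call a symmetric trace-free tensor $\tau$ {\em admissible} if
$\dv\tau=\mathcal{D}(\gamma)$. For each admissible $\tau$ there is a normal
formal metric $\og[\tau]$ for which $\gamma_x$ has an expansion in powers of
$x$ and $x^n\log x$, and $\tau$ is the trace-free part of the coefficient
of $x^n$. The trace of this coefficient, and the terms preceding it, depend
only on $\gamma$. There are no logarithms if $n$ is odd, or if the
obstruction tensor of $\gamma$ vanishes.

\begin{lemma}\label{tau}
Let $C\subset M$ be compact and causally convex, possibly empty. An
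admissible tensor given near $C$ agrees, near $C$, with an admissible
tensor on $M$.
\end{lemma}
\pf Cut off the given tensor to obtain a trace-free $\tau$ on $M$. Then
$j=\mathcal{D}(\gamma)-\dv\tau$ vanishes near $C$. Take $a<b$ with
$C\subset\{a<t<b\}$. The open sets
$$
M_+=\{t>a\}\setminus J^-(C),\qquad M_-=\{t<b\}\setminus J^+(C)
$$
cover $M\setminus C$. So $j=j_++j_-$ with $\supp j_\pm\subset M_\pm$.

Let $\xi$ be the geodesic spray on the bundle of non-zero future null
vectors, and $d\pi$ the invariant measure on its fibres. For a function $f$
with compact support over each compact subset of $M$, the tensor
$\int f\,p\otimes p\,d\pi$ is trace-free. Its divergence is
$\int(\xi f)\,p\,d\pi$, as in the massless Vlasov equation. Since null
vectors span, we can find such a function $f_0$, supported over
$\supp j_+$, with $\int f_0\,p\,d\pi=j_+^\sharp$. (Take a fixed cut-off
times a function linear in $p$.) Solve $\xi f=f_0$ with $f=0$ for
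$t\leq a$. By global hyperbolicity $f$ is smooth, and has compact support
over compact sets. This gives a trace-free $\tau_+$ with $\dv\tau_+=j_+$.
It is supported in $J^+(\supp j_+)$, which is closed and misses $C$.
Reversing time gives $\tau_-$, and $\tau+\tau_++\tau_-$ is the required
tensor. \epf

\begin{proposition}\label{extend}
A normal formal metric over an open subset of $M$ equals $\og[\tau]$,
modulo $\cA^\infty$, for a unique admissible $\tau$. Consequently a
Poincar\'e germ along a compact causally convex set extends to a normal
formal metric over $M$.
\end{proposition}
We call $\tau$ the {\em stress tensor}. For related expansions see
\cite{Sh}.

\medskip
\pf For a normal metric, with a prime denoting $\partial_x$ and with traces
and connection taken for $\gamma_x$, formula \nn{E} reads
$$
\begin{aligned}
-2xE_{ab}&=\big(x\gamma_x''+(1-n)\gamma_x'-(\tr\gamma_x')\gamma_x
-x\gamma_x'\gamma_x^{-1}\gamma_x'\\
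&\hspace{35mm}+\tfrac x2(\tr\gamma_x')\gamma_x'-2x\Ric(\gamma_x)\big)_{ab},\\
-2xE_{xx}&=x\tr\gamma_x''-\tr\gamma_x'-\tfrac x2|\gamma_x'|^2,\\
2E_{xa}&=(\dv\gamma_x'-d\tr\gamma_x')_a .
\end{aligned}
$$
Let $k$ be the difference of two normal formal metrics, and suppose that
$k\in\cA^s$ with $s>0$. Since $\gamma_x'\in\cA^1$, the first two equations
give
$$
\theta(\theta-n)k-(\theta\tr_\gamma k)\gamma\in\cA^{s+2},\qquad
\theta(\theta-2)\tr_\gamma k\in\cA^{s+2}.
$$
Subtracting the trace of the first from the second, we find that
$\tr_\gamma k$ and $\theta(\theta-n)k$ are in $\cA^{s+2}$. Apply Lemma
\ref{ode} with half-integer exponents. We reach $k\in\cA^{n-1/2}$, and then
$k=x^nk_0+\cA^{n+3/2}$ with $k_0$ trace-free. The third equation gives
$\dv k_0=0$. If $k_0=0$ then the iteration continues, and
$k\in\cA^\infty$.

By Lemma \ref{tau} there is an admissible $\tau_0$. Comparing the given
metric with $\og[\tau_0]$, and then with $\og[\tau_0+k_0]$, proves the
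first claim. For the second, extend $\tau$ by Lemma \ref{tau} and cut off
the $\cA^\infty$ difference. \epf

\section{The Einstein-dust system}\label{system}

In this section and the next, $\Sigma$ is closed and we work over the slab
$[-1,T]\times\Sigma$. Pointwise norms are taken with
$dx^2+N^2dt^2+\sigma_t$. We put
$$
|f|_{s,t}^2=\sum_{j\leq s}\int_{[-1,t]\times\Sigma\times(0,\infty)}
|Z^jf|^2\,x^{1-n}\,dx\,dv_\gamma ,\qquad |f|_s=|f|_{s,T}.
$$

Let $\nu$ be the future unit normal of the slices in $M$. Choose vector
fields $Y_j$ along the slices with
$\sum Y_j\otimes Y_j=\frac14\sigma_t^{-1}$. Let $V_i$ run through the unit
timelike fields
$$
\nu,\qquad (1+|Y_j|^2)^{1/2}\nu+Y_j,\qquad (1+|Y_j|^2)^{1/2}\nu-Y_j .
$$
Fix a sign $\pm$. The vectors $\pm\partial_x+V_i$ are null for $\eta$, and
they span each tangent space. So for a metric $\hg$ near $\eta$ the vectors
$$
k_i=(\eta^{-1}\hg)^{-1/2}(\pm\partial_x+V_i)
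$$
are null for $\hg$, and they span. With the sign $+$ they point away from
$M$.

The {\em background} is a formal metric $\og$, defined for all $x>0$. We
assume that $\og=\eta$ for $x\geq x_0$, and that $|\og-\eta|\leq\epsilon_0$
where $\epsilon_0$ is below a small constant depending on $n$. We are also
given a symmetric tensor $F\in\cA^\infty$, equal to $E(\og)$ for $t\leq0$
and for $x\geq x_0$. Put
$$
e_s=|x^{-n}(E(\og)-F)|_{s+1},\qquad s_0=n+4 .
$$
Constants may depend on $n,T,x_0,\epsilon_0$, on a lower bound for the
injectivity radius of $\sigma_0$, on $C^\infty$ bounds for its curvature
and for $N^{\pm1},\sigma_t^{\pm1},Y_j$, and on bounds for $\og-\eta$ in
$\cA^2$ and for $F$ in $\cA^n$. They do not depend on the volume of
$\Sigma$.

\begin{proposition}\label{stab}
There is a constant $e>0$ with the following property. If
$e_{s_0}\leq e$, then there are a metric $\hg=\og+h$ with $h\in\cA^2$, and
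functions $\rho_i\in\cA^0$, such that
\begin{equation}\label{ED}
E(\hg)=F+x^{n-1}\sum_i\rho_i\,k_i^\flat\otimes k_i^\flat .
\end{equation}
Moreover the following hold.
\begin{enumerate}
\item[(i)] Each seminorm of $h$ in $\cA^2$, and of $\rho$ in $\cA^0$, is at
most $C_se_s$ for some $s$.
\item[(ii)] $h$ and $\rho$ vanish for large $x$. They are supported over the
causal future of the projection of $\supp(E(\og)-F)$ to $M$, taken for the
metric $\gamma^\lambda=\gamma-\lambda N^2dt^2$ with
$\lambda=C(n)\epsilon_0$.
\item[(iii)] There is a linear system
$k_i(\rho_i)=\sum_ja_{ij}\rho_j+J_i$, where $a_{ij}\in\cA^0$ and the
$J_i\in\cA^\infty$ are supported in $\supp F$.
\item[(iv)] If the sign is $+$ then $\rho\in\cA^\infty$, and $\rho$
vanishes near any point $(p,0)$ near which $F$ vanishes. Thus $\hg$ is
formal, and is exact at all such $p$.
\end{enumerate}
\end{proposition}

We first reduce \nn{ED} to a hyperbolic system. For a symmetric tensor $S$,
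put $G=S-\frac12(\tr_{\hg}S)\hg$ and
$$
\cB_{\hg}S=\dv_{\hg}G-\frac{n-1}{x}G(\hn x,\cdot)+\frac{\tr_{\hg}G}{x}\,dx .
$$
This is $x^{-2}$ times the divergence of $G$ for $x^{-2}\hg$, so
$\cB_{\hg}E(\hg)=0$. Let $S$ now be the right-hand side of \nn{ED}. The
dust terms are trace-free, so $\cB_{\hg}S=0$ is equivalent to
$$
\sum_i\big(\dv_{\hg}(\rho_ik_i)\,k_i^\flat+\rho_i\hn_{k_i}k_i^\flat\big)
=J:=-x^{1-n}\cB_{\hg}F .
$$
Choose vectors $\ell_i$, depending smoothly and pointwise on $\hg$, such
that $\sum_i\alpha(\ell_i)k_i^\flat=\alpha$ for all covectors $\alpha$.
Then $\cB_{\hg}S=0$ follows from the transport equations
\begin{equation}\label{dust}
\dv_{\hg}(\rho_ik_i)=\Big(J-\sum_j\rho_j\hn_{k_j}k_j^\flat\Big)(\ell_i).
\end{equation}
These give (iii).

To fix the gauge we define
$$
\begin{aligned}
W_\mu&=\hg^{\alpha\beta}\big(D_\alpha h_{\beta\mu}-\tfrac12D_\mu h_{\alpha\beta}\big)
-x^{-1}\big((n-1)h_{x\mu}+\delta^x_\mu h_{xx}\big),\\
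(\cK W)_{\mu\nu}&=\hn_{(\mu}W_{\nu)}-x^{-1}W(\hn x)\,\hg_{\mu\nu},
\end{aligned}
$$
and we replace \nn{ED} by
\begin{equation}\label{red}
E(\hg)-\cK W=S .
\end{equation}
As unknowns we take
$$
u=(h_{ab},\,h_{xa},\,x^{-1}h_{xx}),\qquad\mbox{and we put}\qquad
v=(Du,\,x^{-1}u),\quad w=x^{-1}v .
$$
Let
$$
R=\partial_x^2-\frac{n-1}{x}\partial_x+\frac{m}{x^2},
$$
where $m=0$ on components with only tangential indices, and $m=n-1$ on the
others. Thus $x^2R$ is $\theta(\theta-n)$ or $(\theta-1)(\theta-n+1)$
respectively.

By finite speed of propagation all our unknowns will be supported in a
fixed range $x\leq x_1$. In the next lemma $a$ denotes various smooth
functions of position and of $w$, for $w$ small, which are bounded in
$\cA^0$ along with their $w$-derivatives.

\begin{lemma}\label{struct}
The equations \nn{red} and \nn{dust} have the form
\begin{equation}\label{sys}
Lu=av+x^{n-2}a\rho+f,\qquad k_i(\rho_i)=a\rho+av+f_i,
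\end{equation}
where
$$
L=\square_\gamma+R+x^2a^{\alpha\beta}D_\alpha D_\beta,\qquad
k_i=\pm\partial_x+V_i+x^2a^\alpha D_\alpha .
$$
Here $x^2a^{\alpha\beta}=\hg^{\alpha\beta}-\eta^{\alpha\beta}$. The terms
$f,f_i$ are independent of $(u,\rho)$ and are supported in
$\supp(E(\og)-F)$, and $|f|_s+|x^{(n-1)/2}f_i|_s\leq C_se_s$. Furthermore,
if $\hg-\eta\in\cA^2$ then for any 1-form $W$
\begin{equation}\label{gauge}
2\cB_{\hg}\cK W=LW+\cA^0\cdot(W,\,xDW).
\end{equation}
\end{lemma}
\pf Put $b=(\og-\eta,\,xD\og,\,x^2D^2\og,\,x^2{\rm Rm}(\gamma))\in\cA^2$.
From \nn{E}, and the usual cancellation of second derivatives in a wave
gauge,
$$
-2x^2\big(E(\hg)-\cK W-E(\og)\big)
=x^2\hg^{\alpha\beta}D_\alpha D_\beta h+\Phi(b,h,xDh).
$$
Here $\Phi$ is a universal smooth expression, formed using $\eta$ and $dx$,
with no further dependence on $x$ and with $\Phi(b,0,0)=0$. Its arguments
are $x^2$ times bounded quantities when $w$ is bounded. So, by Taylor's
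theorem, $\Phi$ differs from its linear part at the origin by
$x^2a\cdot(h,xDh)$.

The linear part may be computed with $\og=\eta$ flat. Write
$P=\square_\eta-(n-1)x^{-1}\partial_x$ and
$B_\mu=\partial^\alpha h_{\alpha\mu}-\frac12\partial_\mu\tr h$. The
linearisation of \nn{E} is
$$
-\tfrac12Ph_{\mu\nu}+\partial_{(\mu}B_{\nu)}
-\frac{n-1}{x}\partial_{(\mu}h_{\nu)x}
+\Big(\frac{n\,h_{xx}}{x^2}-\frac{B_x}{x}\Big)\eta_{\mu\nu}.
$$
Put $\phi=h_{xx}/x$. Subtracting $\cK W$ and multiplying by $-2$ leaves
$$
Ph_{\mu\nu}+2(n-1)x^{-2}\delta^x_{(\mu}h_{\nu)x}
-2\delta^x_{(\mu}\partial_{\nu)}\phi .
$$
The $ab$, $xa$ and $xx$ components of this are
$$
Ph_{ab},\qquad \Big(P+\frac{n-1}{x^2}\Big)h_{xa}-\partial_a\phi,\qquad
x\Big(P+\frac{n-1}{x^2}\Big)\phi .
$$
We divide the $xx$ equation by $x$. The remainder $a\cdot(h,xDh)$ still has
the form $av$ after this division. So does the term
$2x^{-1}(\hg^{x\beta}-\eta^{x\beta})D_\beta\phi$, which comes from the
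principal part. This gives the first equation of \nn{sys}.

For the second, note that $\hn k_i$ involves only one derivative of $\hg$.
Also $J=x^{1-n}\cB_{\og}(E(\og)-F)+av$, since $\cB_{\og}E(\og)=0$ and
$F\in\cA^n$.

The same homogeneity argument reduces \nn{gauge} to the flat case. There
the trace reversal of $\cK W$ is
$$
G_{\mu\nu}=\partial_{(\mu}W_{\nu)}
+\tfrac12\big((n-1)x^{-1}W_x-\dv W\big)\eta_{\mu\nu},
$$
and $\tr G=\frac12(n-1)\big((n+1)x^{-1}W_x-\dv W\big)$. On substitution
into $\cB$ the terms in $x^{-1}\dv W$ and $x^{-1}\partial_\mu W_x$ cancel.
We obtain
$2(\cB\cK W)_\mu=PW_\mu+(n-1)x^{-2}\delta^x_\mu W_x$, as claimed. \epf

\section{Energy estimates}\label{energy}

Let $\cH$ be the space of fields which are smooth for $x>0$, vanish for
$t\leq0$ and for large $x$, and have all the norms $|\cdot|_s$ finite. We
write $\tilde\rho=x^{(n-1)/2}\rho$, so that $|\tilde\rho|_s$ is an
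unweighted norm of $\rho$. The Sobolev inequality in the variables
$(t,y,\log x)$ gives
\begin{equation}\label{sob}
|Z^jf|\leq Cx^{(n-2)/2}|f|_{j+n}.
\end{equation}
Recall also Hardy's inequality
\begin{equation}\label{hardy}
\frac{n^2}{4}\int_0^\infty|x^{-1}u|^2x^{1-n}dx\leq
\int_0^\infty|\partial_xu|^2x^{1-n}dx ,
\end{equation}
which holds when both sides are finite. The essential point is that
$n^2/4>n-1\geq m$.

\begin{lemma}\label{lin}
Fix the coefficients of $L$ and $k_i$ to be those of a metric $\hg$ with
$\hg-\eta\in\cA^2$ and $|\hg-\eta|\leq2\epsilon_0$.

{\rm(a)} If $v=(Du,u/x)\in\cH$, then
$$
|v|_{0,t}^2\leq C\int_0^t|Lu|_{0,t'}^2\,dt' .
$$
For each $f\in\cH$ there is such a $u$ with $Lu=f$.

{\rm(b)} Let $\tilde\rho\in\cH$, and if the sign is $+$ let
$\rho\in\cA^{1/2}$. Then
$$
|\tilde\rho|_{0,t}^2\leq C\int_0^t|x^{(n-1)/2}k_i(\rho)|_{0,t'}^2\,dt' .
$$
For each $f$ with $x^{(n-1)/2}f\in\cH$ there is such a $\rho$ with
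$k_i(\rho)=f$.

The constant $C$ involves only one $Z$-derivative of $x^{-2}(\hg-\eta)$.
Supports propagate with bounded speed in $x$, and within the cones of
$\gamma^\lambda$ along $M$.
\end{lemma}
\pf (a) Write $c=\hg^{-1}-\eta^{-1}$. For $0\leq\beta\leq1$ put
$$
\vartheta=\frac{x}{x+\beta},\qquad
L_\beta=\square_\gamma+\vartheta^2(R+c^{\mu\nu}D_\mu D_\nu).
$$
Suppose first that $u$ vanishes near $x=0$. Pair $L_\beta u$ with
$\vartheta^{-2}x^{1-n}\nabla_\nu u$, using the positive definite fibre
metric, and integrate by parts. Note that $R$ is symmetric for
$x^{1-n}dx$. The energy on a time slice is the integral, with weight
$x^{1-n}$, of
$$
\vartheta^{-2}|\nabla u|^2+|\partial_xu|^2-m|x^{-1}u|^2+O(|c|\,|Du|^2).
$$
By \nn{hardy}, for small $\epsilon_0$ this is comparable to the integral of
$\vartheta^{-2}|\nabla u|^2+|v|^2$. The remaining terms are bounded by the
same quantity, because $Dc$ and $c/x$ are bounded. Gronwall's lemma
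therefore bounds the energy at time $t$ by
$C|\vartheta^{-1}L_\beta u|_{0,t}^2$, uniformly in $\beta$.

For $\beta=0$ the calculation is valid whenever $v\in\cH$. Indeed a cut-off
at $x\sim\delta$ produces errors bounded by the weighted integral of
$|v|\,(|v|+x^{-1}|\nabla u|)$ over $x\sim\delta$, and this tends to zero.
Integrating in $t$ gives the estimate.

For existence, suppose first that $f$ vanishes near $x=0$, and take
$\beta>0$. The speed of $L_\beta$ in the $x$ direction is $O(x)$. So
$L_\beta u=f$ has a smooth forward solution which vanishes near $x=0$. Now
$\vartheta^2R=(x+\beta)^{-2}x^2R$, and $x^2R$ commutes with $\theta$. Hence
\begin{equation}\label{comm}
[\vartheta^2R,\theta]=2\vartheta\cdot\vartheta^2R
=2\vartheta\big(L_\beta-\square_\gamma-\vartheta^2c^{\mu\nu}D_\mu D_\nu\big).
\end{equation}
Also $\nabla$ commutes with $\vartheta^2R$, and $c^{\mu\nu}D_\mu D_\nu$ is
a second order operator in $Z$ with coefficients in $\cA^0$. By induction,
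$\vartheta^{-1}L_\beta Z^ju$ is bounded by derivatives of $f$ and by the
energies of $u,\dots,Z^ju$. Thus all these energies are bounded
independently of $\beta$. Let $\beta\to0$. We obtain a solution with
$|v|_s\leq C_s|f|_s$ for all $s$. A general $f$ is the limit of its
cut-offs. The support statement holds for each $L_\beta$, and passes to the
limit.

(b) Multiply by $\rho$ and integrate over $\{x\geq\delta\}$, with no
weight. The divergence of $k_i$ is bounded. The term at $x=\delta$ has the
favourable sign if the sign is $-$, and tends to zero if the sign is $+$.

For existence take $f$ vanishing near $x=0$, and integrate along the
characteristics. For the sign $+$ we take the solution which vanishes near
$x=0$. For the sign $-$ the backward characteristics do not reach $x=0$.
The only commutator of $k_i$ with a $Z$ which is not a combination of the
$Z$ comes from $[\partial_x,\theta]=\partial_x$, and $\pm\partial_x-k_i$ is
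such a combination. So the estimate on $\{x\geq\delta\}$ bounds all the
$Z^j\rho$, and the equation then bounds $Z^j\partial_x\rho$. By \nn{sob},
$\partial_x\rho$ is bounded in $\cA^{-1/2}$. Thus for the sign $+$, $\rho$
is bounded in $\cA^{1/2}$. We may now pass to general $f$. \epf

\noindent{\bf Proof of Proposition \ref{stab}:} For $U=(u,\rho)$ put
$$
\|U\|_{s,t}=|v|_{s,t}+|\tilde\rho|_{s,t},\qquad
A(U)=\sup\big(|w|+|Zw|+|\rho|+|Z\rho|\big).
$$
Fix $A_0\leq1$ so small that $A(U)\leq A_0$ implies $|h|\leq\epsilon_0$.
Let $U'$ have $v',\tilde\rho'\in\cH$, with $u'\in\cA^2$, $\rho'\in\cA^0$
and $A(U')\leq A_0$. Evaluate the coefficients and the right-hand sides of
\nn{sys} at $U'$, and let $U$ be the solution given by Lemma \ref{lin}. We
claim that
\begin{align}
\|U\|_{s,t}^2&\leq C_s\int_0^t
\big((1+A(U))^2\|U'\|_{s,t'}^2+e_s^2\big)\,dt',\label{tame}\\
A(U)&\leq C\big(\|U\|_{s_0,T}+(1+A(U))\|U'\|_{s_0,T}+e_{s_0}\big).\label{ptw}
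\end{align}

We apply Moser's composition and commutator inequalities
\cite[Chapter 13]{Ta} on unit cubes in $(t,y,\log x)$, and sum. On each
cube the weight is comparable to a constant. Since
$a(w')v'=x\,a(w')w'$ and $w'$ is bounded, this term has norm at most
$C_s|v'|_{s,t}$. The terms containing $\rho'$ are bounded by
$C_s\|U'\|_{s,t}$ as well. Here we use that, because $n\geq3$,
$$
x^{n-2}|\rho'|\leq C|\tilde\rho'|,\qquad x^{(n-1)/2}|w'|\leq C|v'| .
$$
Next, $x^2a(w')DDu$ has the form $x\,a(w')Zv$. On a cube, the commutator of
$Z^j$ with the factor $a(w')$, for $j\leq s$, contributes at most
$$
C_s\big(\|v\|_{H^s}+A(U)\,\|xw'\|_{H^s}\big).
$$
The coefficient of $k_i$ is treated in the same way. The remaining
commutators are handled as in Lemma \ref{lin}, using \nn{comm} with
$\beta=0$. Applying that lemma to $Z^jU$, and then Gronwall's lemma, gives
\nn{tame}.

Now solve the equations for $Ru$ and $\partial_x\rho$. The same
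inequalities bound $|Ru|_{s_0-1}$ and
$|x^{(n-1)/2}\partial_x\rho|_{s_0-1}$ by the right-hand side of \nn{ptw}.
By \nn{sob} it follows that
$$
u=O(x^{3/2}),\qquad x^2Ru=O(x^{5/2}),\qquad \partial_x\rho=O(x^{-1/2}),
$$
together with two $Z$-derivatives. The smaller root of $x^2R$ is at most
$1$, and the larger is an integer which is at least $2$. So the
integrations in Lemma \ref{ode} give $u=O(x^2)$, again with two
derivatives. Also $\rho$ and $Z\rho$ are bounded. This proves \nn{ptw}.

The last argument applies to any number of derivatives. Since
$v,\tilde\rho\in\cH$, it shows, without using $A(U)$, that
\begin{equation}\label{decay}
u\in\cA^2,\qquad h_{ab}\in\cA^{5/2},\qquad \rho\in\cA^0 .
\end{equation}
For $h_{ab}$ we have used that the larger root is $n\geq3$. In particular
$A(U)$ is finite.

We iterate, starting from $U^0=0$. Suppose that $A(U^j)\leq A_0$ and that,
for all $s$,
\begin{equation}\label{ind}
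\|U^j\|_{s,t}^2\leq e_s^2\big(\exp(4C_st)-1\big).
\end{equation}
Then \nn{tame} and \nn{ptw} give
$A(U^{j+1})\leq C(1+A(U^{j+1}))e_{s_0}$. So $A(U^{j+1})\leq A_0$ if $e$ is
small, and then \nn{tame} gives \nn{ind} for $U^{j+1}$. The bound on $A$
controls $DDu^j$ and $xD\rho^j$ pointwise. Therefore Lemma \ref{lin},
applied to differences, gives
$$
\|U^{j+1}-U^j\|_{0,t}^2\leq C\int_0^t\|U^j-U^{j-1}\|_{0,t'}^2\,dt' .
$$
The iterates converge in this norm, and by interpolation in every norm. The
limit solves \nn{sys}, and satisfies \nn{decay} and (i). Each iterate
satisfies (ii), so the limit does too.

Next we show that $W=0$. We have $\cB_{\hg}S=0$ by \nn{dust}, and so
$\cB_{\hg}\cK W=0$ by \nn{red}. From \nn{decay} and the definition of $W$,
$$
W_a\in\cA^1,\qquad W_x\in\cA^{3/2}.
$$
These exponents exceed the smaller roots, which are $0$ and $1$
respectively. By \nn{gauge}, $W\in\cA^s$ implies $x^2RW\in\cA^{s+2}$. So
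repeated use of Lemma \ref{ode} gives $W\in\cA^{n-1}$. Since $n-1>n/2$, and
$W=0$ for $t\leq0$, we have $(DW,W/x)\in\cH$. Now \nn{gauge}, Lemma
\ref{lin}(a) and Gronwall's lemma give $W=0$. Thus \nn{ED} holds.

It remains to prove (iv). The iterates are bounded in $\cA^{1/2}$, so
$\rho\in\cA^{1/2}$. If $\rho\in\cA^s$ with $s>0$, then (iii) gives
$\partial_x\rho\in\cA^s$ and so $\rho\in\cA^{s+1}$. Hence
$\rho\in\cA^\infty$. Suppose that $F=0$ near $(p,0)$. For large $\Lambda$
and small $r$, consider the cone
$\{(y,x):{\rm dist}(y,p)<\Lambda(r-x)\}$. A backward characteristic from a
point of this cone stays in it until it reaches $x=0$ or $t\leq0$, where
$\rho=0$. In the cone the system (iii) is homogeneous. So Gronwall's lemma
in the variable $x$ shows that $\rho=0$ there. \epf

\section{The Poincar\'e-Einstein collar}\label{collars}

\begin{theorem}\label{collar}
Let $(M,\gamma)$ be a smooth globally hyperbolic Lorentzian manifold of
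dimension $n\geq3$. On a neighbourhood of $M\times\{0\}$ in
$M\times[0,\infty)$ there is a Poincar\'e-Einstein metric
$g^+=x^{-2}(dx^2+\gamma_x)$ with $\gamma_0=\gamma$. It is smooth for $x>0$,
and $x^2g^+$ is $C^{n-1}$ up to the boundary. If $n$ is odd, or the
obstruction tensor vanishes, then $x^2g^+$ is smooth up to the boundary.

Moreover $x^2g^+$ may be chosen to extend any given Poincar\'e germ along a
compact causally convex set $C\subset M$.
\end{theorem}

The main step is to enlarge $C$ by a compact amount.

\begin{lemma}\label{enlarge}
Let $C\subset C'$ be compact, with $C$ causally convex or empty. Every
Poincar\'e germ along $C$ extends to a Poincar\'e germ along $C'$.
\end{lemma}
\pf Translate $t$, and choose $T$, so that $C'\subset\{1<t<T-2\}$. The
compact set $J^+(C')\cap\{t\leq T\}$ lies over a relatively compact open
set $\Omega\subset\Sigma$. Replace $\Sigma$ by the double of a larger
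domain, and $\gamma$ by a metric \nn{split} which agrees with it over
$\Omega$. Then $C$ is still causally convex. So we may assume that $\Sigma$
is closed.

By Proposition \ref{extend}, the germ extends to a normal formal metric
$\og$. Let $O\supset C$ be the open set of points at which $\og$ is exact.
The compact set $C'\setminus O$ misses $J^+(C)\cap J^-(C)$. It is therefore
a union of compact sets $K_+$ and $K_-$ with
$$
K_+\cap J^-(C)=\emptyset,\qquad K_-\cap J^+(C)=\emptyset .
$$
Choose functions $\zeta_\pm$, equal to $1$ near $K_\pm$, whose supports lie
in $\{1<t<T-2\}$ and miss $J^\mp(C)$. By the Arzel\`a-Ascoli theorem, this
disjointness persists for $\gamma^\lambda$ when $\lambda$ is small. Fix
$\epsilon_0$ accordingly. Cut off $\og-\eta$ at a small value of $x$, so
that $|\og-\eta|\leq\epsilon_0/2$. This does not change $\og$ near the
boundary.

Let $\zeta$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on
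$[2,\infty)$. Put
$$
F=\big(1-\zeta_+\,\zeta(x/\epsilon)\big)E(\og).
$$
Since $E(\og)\in\cA^\infty$, we have $F\to E(\og)$ in $\cA^\infty$ as
$\epsilon\to0$. So the constants in Proposition \ref{stab} do not depend on
$\epsilon$, and every $e_s$ tends to zero. Apply the Proposition with the
sign $+$ and with $\epsilon$ small. By (iv) the resulting metric $\hg$ is
formal, and is exact on $K_+$ and on the part of $O$ in the slab. By (ii)
it equals $\og$ near $C$. By (i) we have $|\hg-\eta|\leq\epsilon_0$.

Now repeat this with the time reversed, using $\hg$ as the background and
$\zeta_-$ as the cut-off. The new metric still equals $\og$ near $C$. It
may differ from $\hg$ near $K_+$, but by (iv) it is exact wherever $\hg$
was. It is also exact on $K_-$, and hence on all of $C'$. Lemma
\ref{normal} makes it normal, without changing it near $C$. \epf

\noindent{\bf Proof of the Theorem:} Exhaust $M$ by compact causally convex
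sets $C=C_0\subset C_1\subset\cdots$, each in the interior of the next. If
no germ is given we take $C=\emptyset$. The Lemma gives Poincar\'e germs
along the $C_j$, each extending the previous one. By paracompactness,
compatible germs at the points of the closed set $M\times\{0\}$ are the
germs of one metric on a neighbourhood of that set. The boundary regularity
follows from Proposition \ref{extend}. \epf

\begin{corollary}\label{dense}
Let $\tau$ be admissible on $M$, and let $K\subset M$ be compact. The stress
tensors of the collars in Theorem \ref{collar} come arbitrarily close to
$\tau$ in $C^\infty(K)$.
\end{corollary}
\pf Take a compact causally convex neighbourhood $C'$ of $K$. In the proof
of Lemma \ref{enlarge}, take $C=K_-=\emptyset$ and a background equal to
$\og[\tau]$ near $C'$. As $\epsilon\to0$ we have $h\to0$ in $\cA^2$ and
$J\to0$ in $\cA^\infty$. The proof of (iv) then gives $\rho\to0$ in
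$\cA^\infty$, and so $E(\hg)\to E(\og)$ in $\cA^\infty$. The stress tensor
is obtained by the integrations in Lemma \ref{normal} and Proposition
\ref{extend}, and these depend continuously on $\hg\in\eta+\cA^2$ and
$E(\hg)\in\cA^\infty$. So it tends to $\tau$ on $K$. Finally, extend the
germ along $C'$ by Theorem \ref{collar}. \epf

\noindent{\bf Remark:} A finite union of compact causally convex sets,
no two of which are causally related, is causally convex. So the bulk
metric can be prescribed independently near each of them.

\section{Fillings}\label{fillings}

\begin{theorem}\label{fill}
Let $X$ be a compact connected $n$-manifold, $n\geq3$, with non-empty
boundary $\Sigma$. Let $\gamma$ be any metric of the form \nn{split} on
$\R\times\Sigma$. Then $\R\times X$ carries a Poincar\'e-Einstein metric
with conformal infinity $[\gamma]$, having the regularity stated in Theorem
\ref{collar}.
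\end{theorem}

We identify a neighbourhood of $\Sigma$ in $X$ with $\Sigma\times[0,1)$. We
first need one solution near a copy of $X$, for some boundary metric. For
this we use Proposition \ref{stab} with the sign $-$, so that the dust
leaves through the boundary.

\begin{lemma}\label{seed}
Let $\sigma$ be a Riemannian metric on $\Sigma$. There is a smooth function
$f$ on $X$, equal near $\Sigma$ to a constant $t_1\in(0,1)$, and a metric
$g^+$ with $\Ric(g^+)=-ng^+$ near the graph $\{t=f\}$ in $\R\times X$, such
that $x^2g^+$ is a Poincar\'e germ for $-dt^2+\sigma$ along
$\{t_1\}\times\Sigma$.
\end{lemma}
\pf By averaging we find an admissible tensor for $-dt^2+\sigma$, and then
a normal formal metric $\og_*$, which are invariant under $t\mapsto-t$. The
slice $t=0$ is totally geodesic for $x^{-2}\og_*$. So its induced metric
$q_*$ has scalar curvature $-n(n-1)+O(x^\infty)$. Truncate the expansion of
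$x^2q_*$ after order $n-1$, and extend the result over $X$. This gives a
smooth conformally compact metric $q$.

By the solution of the singular Yamabe problem \cite{ACF,AM}, there is a
metric $q'=(1+\psi)^{4/(n-2)}q$ with scalar curvature $-n(n-1)$, where
$\psi\to0$ at $\Sigma$. The function $\psi$ satisfies
$\Delta_q\psi-a\psi=O(x^{n-1})$, with $a\to n$ at $\Sigma$. Since
$(\Delta_q-a)x^{n-1}=(-n+o(1))x^{n-1}$, the maximum principle gives
$\psi=O(x^{n-1})$. By interior estimates, $q'-q_*$ and all its covariant
derivatives are $O(x^{n-1})$, measured with $q$.

The pair $(q',0)$ solves the vacuum constraints. Let $g'$ be its
development \cite{CB}, written on a neighbourhood of $t=0$ in the interior
of $\R\times X$. We use the wave gauge relative to a metric which equals
$x^{-2}\og_*$ near the boundary.

Now rescale. For small $\delta$ we use $x/\delta$ and $t/\delta$ as new
coordinates, still called $x$ and $t$, and replace $\sigma$ by
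$\delta^{-2}\sigma$. The geometry of $\Sigma$ is then bounded uniformly in
$\delta$, and its volume is $O(\delta^{1-n})$. On bounded ranges of $x$ and
$t$, the tensor $\og_*-\eta$ is $O(\delta^2)$ in $\cA^2$, and $E(\og_*)$ is
$O(\delta^\infty)$ in $\cA^\infty$. By local existence and continuous
dependence for the reduced Einstein equations, there is a $t_0\in(0,1)$,
independent of $\delta$, such that
$$
x^2g'-\og_*=O(\delta^{n-1})\quad\mbox{in every $C^j$, for }
\ 1\leq x\leq21,\ \ |t|\leq t_0 .
$$

Let $\chi_1(t,x)$ be a cut-off supported in this region, and equal to $1$
for $2\leq x\leq20$, $|t|\leq t_0/2$. Put
$\og=\og_*+\chi_1(x^2g'-\og_*)$, cut off to $\eta$ between $x=23$ and
$x=24$. Let $\chi_2(t,x)$ be supported in $\{t\geq t_0/4,\ x\leq22\}$, and
equal to $1$ on $\{t\geq t_0/2,\ x\leq21\}$. Put
$$
F=(1-\chi_2)E(\og),\qquad T=6 .
$$
Then $e_s=O(\delta^{n-1}\cdot\delta^{(1-n)/2})$, which tends to zero. The
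constants in Proposition \ref{stab} are independent of $\delta$. So for
small $\delta$ the Proposition applies, with the sign $-$, and gives a
metric $\hg$. It equals $\og$ for $t\leq t_0/4$.

For $t\geq0$, the support of $F$ lies in
$\{t\leq t_0/2,\ x\leq2\}\cup\{x\geq20\}$. Along each $k_i$ we have
$-2\leq dx/dt\leq-\frac12$. Thus backward characteristics remain in the
region
$$
2-\tfrac12\max(t-\tfrac{t_0}{2},\,0)<x<20-2t
$$
until they reach $t=0$, and $F=0$ in this region. By (iii), $\rho=0$ there,
and so $x^{-2}\hg$ is Einstein there. This metric continues $g'$, and $\hg$
is exact at the points of $\{5\}\times\Sigma$.

In the rescaled coordinates, take $0\leq f\leq5$ with $f=5$ for $x\leq4$
and $f=0$ outside $\{x<5\}$. Its graph lies in the Einstein region just
obtained. Finally, pull back by the map of Lemma \ref{normal}, cut off to
be the identity outside a thin collar. In the original coordinates
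$t_1=5\delta$. \epf

\noindent{\bf Proof of the Theorem:} Choose an auxiliary metric $\gamma'$
of the form \nn{split}, equal to $-dt^2+\sigma$ for $t\leq1$ and to
$\gamma$ for $t\geq2$. A slice $\{t\}\times\Sigma$ is compact and causally
convex. So by Theorem \ref{collar} the germ of Lemma \ref{seed} extends to
a collar for $\gamma'$.

Inside this collar, and very near $\Sigma$, modify $f$ so that it rises
from $t_1$ to $3$ and equals $3$ near $\Sigma$. We then have an Einstein
metric near the new graph $\Gamma$. Along $\{3\}\times\Sigma$ it gives a
Poincar\'e germ for $\gamma$. Use Theorem \ref{collar} again to extend this
germ to a collar for $\gamma$. The closed sets $\Gamma$ and
$\R\times\Sigma$ meet only in $\{3\}\times\Sigma$, where the two germs
agree. Together they define an Einstein metric on a neighbourhood
$\mathcal{U}$ of $\Gamma\cup(\R\times\Sigma)$, with conformal infinity
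$[\gamma]$.

Since $X$ is compact, there is a smooth positive function $\mu$ on its
interior, tending to infinity at $\Sigma$, such that $\mathcal{U}$ contains
$\{|t-f|<\mu\}$. Let $\Psi:\R\to(-1,1)$ be a diffeomorphism which is the
identity near $0$. Then
$$
(t,p)\mapsto\Big(f(p)+\mu(p)\,\Psi\big(\tfrac{t-f(p)}{\mu(p)}\big),\ p\Big)
$$
is the identity near each boundary point. So it extends to an embedding of
$\R\times X$ in $\mathcal{U}$. The pull-back is the required metric. \epf

\noindent{\bf Remark:} Global hyperbolicity enters in Lemma \ref{tau} and
in the exhaustion argument, and the Lorentzian signature in the energy
estimates. We have not settled the smooth collar problem for Lorentzian
manifolds with closed causal curves, or in other indefinite signatures.

\end{document}
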